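\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\dm}{\,d\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tail}{\operatorname{Tail}}
\allowdisplaybreaks

\begin{document}

\title[Nonuniformly elliptic nonlocal equations]{Gradient regularity for nonuniformly elliptic nonlocal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop an interior Schauder theory for the nonlocal equations
$$
\mathrm{P.V.}\int_{\R^d}A\bigl(x,y,u(x)-u(y)\bigr)\frac{dy}{|x-y|^d}=f,
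$$
where $A$ is bounded from below by a fractional $(s,p)$-phase and from above by the sum of this phase and a $(t,q)$-phase. No structure is imposed between these bounds. The function $A$ is $\alpha$-H\"older continuous under simultaneous translations of $x$ and $y$, and may be merely measurable in $x-y$. If $1<p\le q$, $sp>p-1$ and $tq<sp+\alpha$, we prove that bounded local minimizers are locally Lipschitz. If also $p\ge2$ and $tq\le sp+q-p$, their gradients are H\"older continuous. When $tq>sp+\alpha$ and $sp<d$, minimizers can be discontinuous. The proof rests on a telescoping property of monotone functions of difference quotients. It also gives the Lipschitz continuity of bounded minimizers of general local functionals with $(p,q)$-growth and $C^{0,\alpha}$ coefficients for $q<p+\alpha$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

This paper concerns the interior gradient regularity for equations of the form
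\begin{equation}\label{main}
\mathrm{P.V.}\int_{\R^d}A\bigl(x,y,u(x)-u(y)\bigr)\frac{dy}{|x-y|^d}=f(x),
\end{equation}
whose ellipticity is only known to lie between two fractional phases:
\begin{equation}\label{two}
\frac{|\xi|^{p-2}}{|x-y|^{sp}}\lesssim\partial_\xi A(x,y,\xi)\lesssim
\frac{|\xi|^{p-2}}{|x-y|^{sp}}+\frac{|\xi|^{q-2}}{|x-y|^{tq}}.
\end{equation}
Here $1<p\le q$ and $s,t\in(0,1)$. The best known example is the nonlocal double phase equation of De Filippis and Palatucci \cite{DP19}, given by
\begin{equation}\label{dp}
A(x,y,\xi)=\frac{|\xi|^{p-2}\xi}{|x-y|^{sp}}+a(x,y)\frac{|\xi|^{q-2}\xi}{|x-y|^{tq}},\qquad a\ge0.
\end{equation}
If $a$ is continuous, freezing it in \eqref{dp} produces a sum of two uniformly elliptic model operators. Nothing of the kind holds under \eqref{two}. Even at a fixed point, $A$ may follow the lower bound for some directions, distances and values of $\xi$, and the upper bound for others. Thus \eqref{main} is the nonlocal counterpart of the general problems with $(p,q)$-growth introduced by Marcellini \cite{Mar89}.

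\subsection{Overview of related literature}

For the fractional $p$-Laplacian, higher Sobolev and H\"older regularity was obtained by difference quotient methods in \cite{BL17,BLS18,BDLMS}. Biswas and Topp \cite{BT25} reached Lipschitz continuity by the Ishii--Lions method. Giovagnoli, Jesus and Silvestre \cite{GJS} proved $C^{1,\beta}$ regularity for $2\le p<2/(1-s)$, and Zhang \cite{Zha26} treated $1<p<2$ with $sp>p-1$. Gradient estimates for linear equations with irregular kernels, for nonlinear equations with quadratic growth and for measure data are found in \cite{FR24}, \cite{DKLN} and \cite{LZ26}, respectively. In these works the upper and lower ellipticity bounds have the same growth and the same order.

For \eqref{dp}, H\"older continuity was proved in \cite{DP19} when $tq\le sp$. Byun, Ok and Song \cite{BOS22} obtained it for bounded solutions when $a\in C^{0,\alpha}$ and $tq\le sp+\alpha$; see \cite{CKW22} for other nonstandard growth conditions. Lipschitz estimates for $tq\le sp$ are due to Biswas and Sen \cite{BS}. The work closest to ours is that of Fang and Zhang \cite{FZ26}. For translation invariant $a\in C^{0,\alpha}$, they prove Lipschitz continuity of viscosity solutions when $tq\le sp+\alpha$, $2\le p\le1/(1-s)$ and $p\le q\le1/(1-t)$. For translation invariant Lipschitz $a$ and $tq\le sp+\min\{1,q-p\}$, they prove an a priori $C^{1,\beta}$ estimate for solutions of class $C^1$, and they announce the removal of this assumption.

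In the local theory, the gradient regularity for double phase functionals was established by Colombo and Mingione \cite{CM15a,CM15b}; see also \cite{BCM18}. For bounded minimizers the condition is $q\le p+\alpha$, and the examples in \cite{Zhi95,ELM04} show that a bound of this kind is needed. Passing from the double phase structure to general $(p,q)$-growth with H\"older coefficients required different methods. This was achieved by De Filippis and Mingione \cite{DM23,DM25}, who reached the sharp bound $q/p<1+\alpha/d$. For bounded minimizers with $q<p+\alpha$, see \cite{DM20} for higher integrability and \cite{DDP} for double phase problems with nearly linear growth. We are not aware of a nonlocal counterpart of the theory in \cite{DM23,DM25}.

\subsection{Main results}

Our goal is to provide such a theory, for bounded minimizers and with the optimal gap. Put $J_k(\xi)=|\xi|^{k-2}\xi$, $\rho=|x-y|$ and
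$$
\Gamma(\rho,\xi)=\frac{|\xi|^{p-1}}{\rho^{sp}}+\frac{|\xi|^{q-1}}{\rho^{tq}}.
$$
The function $A$ is measurable in $(x,y)$ and continuous in $\xi$. With $\Lambda\ge1$ and $\alpha\in(0,1]$, we use the following assumptions.

\begin{itemize}
\item[$(A_1)$] Symmetry: $A(y,x,-\xi)=-A(x,y,\xi)$.
\item[$(A_2)$] Ellipticity and growth: $\xi\mapsto A(x,y,\xi)-\Lambda^{-1}\rho^{-sp}J_p(\xi)$ is nondecreasing, and $|A(x,y,\xi)|\le\Lambda\Gamma(\rho,\xi)$.
\item[$(A_3)$] H\"older continuity along the diagonal:
$$|A(x+h,y+h,\xi)-A(x,y,\xi)|\le\Lambda|h|^\alpha\Gamma(\rho,\xi).$$
\item[$(A_4)$] Upper ellipticity bound: for $\xi\ne\xi'$,
$$|A(x,y,\xi)-A(x,y,\xi')|\le\Lambda\,\Gamma(\rho,|\xi|+|\xi'|)\frac{|\xi-\xi'|}{|\xi|+|\xi'|}.$$
\end{itemize}
The conditions on the exponents are
\begin{itemize}
\item[$(H_1)$] $1<p\le q<\infty$, $s,t\in(0,1)$ and $sp>p-1$;
\item[$(H_2)$] $tq<sp+\alpha$;
\item[$(H_3)$] $p\ge2$ and $tq\le sp+q-p$.
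\end{itemize}

Equation \eqref{main} is always variational, and we work with its local minimizers (Definition \ref{def1}). In the next two theorems, $u$ is a local minimizer in $B_2$, and $M\ge1$ is a number such that
\begin{equation}\label{M}
\|u\|_{L^\infty(B_2)}+\|f\|_{L^\infty(B_2)}+\Tail_{p-1,sp}(u;2)+\Tail_{q-1,tq}(u;2)\le M.
\end{equation}
A constant is called \emph{universal} if it depends only on $d,s,t,p,q,\alpha,\Lambda$ and $M$.

\begin{theorem}\label{thm1}
Assume $(A_1)$--$(A_4)$ and $(H_1)$--$(H_3)$. There are universal constants $\beta\in(0,1)$ and $C$ such that $u\in C^{1,\beta}(B_1)$ and
$$\|u\|_{C^{1,\beta}(B_1)}\le C.$$
\end{theorem}

The main step is the Lipschitz estimate, which needs less.

\begin{theorem}\label{thm2}
Assume $(A_1)$--$(A_3)$, $(H_1)$ and $(H_2)$. Then $u$ is Lipschitz continuous in $B_{7/4}$, and $\|\nabla u\|_{L^\infty(B_{7/4})}\le C$ with $C$ universal.
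\end{theorem}

Theorem \ref{thm2} includes the singular range $p<2$. It also includes operators with no definite order. For instance, it applies to linear equations with
$$\rho^{-d-2s}\lesssim K(x,y)\lesssim\rho^{-d-2s}+\rho^{-d-2t},\qquad 1<2s\le2t<2s+\alpha,$$
whenever the kernel $K$ satisfies the corresponding form of $(A_3)$. For the model case we obtain the following statement.

\begin{corollary}\label{cor}
Let $A$ be given by \eqref{dp}, where $a$ is symmetric, measurable, bounded and satisfies $|a(x+h,y+h)-a(x,y)|\le\Lambda|h|^\alpha$. Under $(H_1)$ and $(H_2)$, locally bounded local minimizers with bounded $f$ are locally Lipschitz. Under $(H_1)$--$(H_3)$, their gradients are locally H\"older continuous.
\end{corollary}

Compared with \cite[Theorem 1.1]{FZ26}, no a priori differentiability of $u$ and no translation invariance of $a$ is assumed. If $a$ is translation invariant, we may take $\alpha=1$ and $a$ need only be measurable. Our range of exponents then contains theirs, apart from the line $tq=sp+1$.

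The threshold in $(H_2)$ cannot be raised.

\begin{proposition}\label{sharp}
Let $1<p\le q$, $s,t\in(0,1)$, $sp<d$ and $tq>sp+\alpha$. There is a bounded symmetric function $0\le a\in C^{0,\alpha}(\R^{2d})$ such that the problem \eqref{dp}, with $f=0$, has a bounded local minimizer in a ball which is discontinuous at the centre.
\end{proposition}

Our argument does not depend on nonlocality, and it yields the following local statement. We have not seen it in the literature in this generality.

\begin{theorem}\label{thm3}
Let $1<p\le q<p+\alpha$. Let $\Phi:B_2\times\R^d\to[0,\infty)$ be of class $C^1$ in $\xi$, with $\Phi(x,0)=0$. Assume that $\Phi(x,\cdot)-\Lambda^{-1}|\cdot|^p$ is convex and that
$$
|\partial_\xi\Phi(x,\xi)|+\frac{|\partial_\xi\Phi(x,\xi)-\partial_\xi\Phi(x',\xi)|}{|x-x'|^\alpha}\le\Lambda(1+|\xi|)^{q-1}.
$$
If $u$ is a local minimizer of $\int\Phi(x,\nabla u)\,dx$ in $B_2$ and $|u|\le M$, then
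$$\|\nabla u\|_{L^\infty(B_1)}\le C(d,p,q,\alpha,\Lambda,M).$$
\end{theorem}

As usual, a local minimizer here is a function $u\in W^{1,1}_{\rm loc}$ with $\Phi(\cdot,\nabla u)\in L^1_{\rm loc}$ which is minimal under compactly supported $W^{1,1}$ perturbations. No assumption on the Lavrentiev phenomenon is made in any of the theorems.

\begin{remark}
The condition $sp>p-1$ is needed for Lipschitz continuity with bounded $f$, already for the fractional $p$-Laplacian; see \cite{BLS18,Xia26}. The second condition in $(H_3)$, which appears in \cite{FZ26}, says that the two bounds in \eqref{two} are comparable at small scales on Lipschitz functions. We do not treat the borderline $tq=sp+\alpha$, nor the continuity of the gradient when $(H_3)$ fails. We also do not discuss viscosity solutions.
\end{remark}

Let us describe the method. Write $\tau_hu=u(\cdot+h)-u$ and $w_h=\tau_hu/|h|$. Since $w_{2h}(x)$ is the average of $w_h(x)$ and $w_h(x+h)$, every monotone function $G$ satisfies
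\begin{equation}\label{idea}
|G(w_{2h})-G(w_h)|\le|\tau_hG(w_h)|.
\end{equation}
The right side involves the single scale $|h|$. At that scale, the equation for $\tau_hu$ gives a gain of a positive power of $|h|$, precisely when $tq<sp+\alpha$ and $sp>p-1$. Summing \eqref{idea} over dyadic $h$ then yields fractional differentiability of $G(\partial_eu)$, with no loss depending on $G$. Taking powers for $G$ gives a convergent Moser iteration. Taking truncations gives level set inequalities for $\partial_eu$, from which the H\"older continuity follows. We never freeze coefficients or differentiate the equation.

Several ingredients are borrowed. Testing the equation for $\tau_hu$ with powers of $\tau_hu$ comes from \cite{BL17,BLS18}. There the passage from second differences to first differences costs a factor which grows with the integrability exponent, and \eqref{idea} removes this loss. Fractional Caccioppoli inequalities for the gradient go back to \cite{Min11} and are central in \cite{DM23,DM25}; a fractional Moser iteration is used in \cite{DDP}. Mollification arguments that exploit boundedness are familiar from the study of the Lavrentiev phenomenon \cite{BGS22}. The final alternative is the classical one of \cite{DiB83}, used for nonlocal equations in \cite{GJS,FZ26}.

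Section \ref{sec2} collects the preliminaries. The key estimates for differences are proved in Section \ref{sec3}, and Theorem \ref{thm2} follows in Section \ref{sec4}. Section \ref{sec5} establishes the improvement of gradient bounds, which leads to Theorem \ref{thm1} in Section \ref{sec6}. Theorem \ref{thm3} and Proposition \ref{sharp} are proved in Sections \ref{sec7} and \ref{sec8}.

\section{Preliminaries}\label{sec2}

The letters $c,C,N$ denote positive universal constants that may change from line to line. Any further dependence is indicated. We write
$$
\tau_hg(x)=g(x+h)-g(x),\qquad \partial_e^\varrho g=\frac{\tau_{\varrho e}g}{\varrho}\quad(|e|=1),\qquad d\mathfrak m=\frac{dz\,dx}{|z|^d}.
$$
In double integrals, $\bar g=\frac12(g(x)+g(x+z))$, so that $\tau_z(g_1g_2)=\bar g_1\tau_zg_2+\bar g_2\tau_zg_1$. A cut-off between $B_r$ and $B_{r+\delta}$ takes values in $[0,1]$, equals $1$ on $B_r$, is supported in $B_{r+\delta}$ and has Lipschitz constant at most $2/\delta$.

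The space $L^k_\gamma(\R^d)$ consists of the functions with $\int|u|^k(1+|y|)^{-d-\gamma}dy<\infty$, and
$$\Tail_{k,\gamma}(u;R)=\Bigl(\int_{|y|>R}\frac{|u(y)|^k}{|y|^{d+\gamma}}\,dy\Bigr)^{1/k}.$$
We set
$$\sA(x,z,\xi)=A(x+z,x,\xi),\qquad \sF(x,z,\xi)=\int_0^\xi\sA(x,z,\xi')\,d\xi',$$
and often omit the arguments $(x,z)$. The function $\sF$ is nonnegative and convex in $\xi$.

\begin{definition}\label{def1}
A function $u\in L^{p-1}_{sp}(\R^d)\cap L^{q-1}_{tq}(\R^d)$ is a local minimizer for \eqref{main} in an open set $\Omega$ if $\iint_{x,x+z\in K}\sF(\tau_zu)\dm<\infty$ for every compact $K\subset\Omega$, and
$$
\frac12\iint\bigl[\sF(\tau_zu+\tau_z\varphi)-\sF(\tau_zu)\bigr]\dm\ge\int f\varphi\,dx
$$
for every bounded measurable $\varphi$ with compact support in $\Omega$. The left side may equal $+\infty$.
\end{definition}

For \eqref{dp}, convexity shows that every weak solution which can be tested with functions of finite energy is a local minimizer.

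\subsection{Differences}

For $\ell>1$ and any measure, the bound $|g_1-g_2|\le|g_1|+|g_2|$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{cs}
\int|g_1-g_2|^\ell\le\Bigl(\int(|g_1|+|g_2|)^{\ell-2}|g_1-g_2|^2\Bigr)^{1/2}\Bigl(\int(|g_1|+|g_2|)^\ell\Bigr)^{1/2}.
\end{equation}
For $\theta\in(0,1)$ there is $\chi=\chi(d,\ell,\theta)>1$ such that, for $r\le2$ and $\delta\le1$,
\begin{equation}\label{emb}
\|g\|_{L^{\ell\chi}(B_r)}\le\frac C{\delta^N}\Bigl(\sup_{|z|\le\delta}\frac{\|\tau_zg\|_{L^\ell(B_{r+2\delta})}}{|z|^\theta}+\|g\|_{L^\ell(B_{r+2\delta})}\Bigr).
\end{equation}
This is the Sobolev embedding of $W^{\theta/2,\ell}$, see \cite{DPV12}, applied to $g$ times a cut-off.

\begin{lemma}\label{avg}
Let $|e|=1$ and $Z=B_{\varrho/8}(\varrho e)$. Then
$$
\sup_{|z|\le\varrho}\|\tau_zg\|^\ell_{L^\ell(B_r)}\le C(d,\ell)\fint_Z\|\tau_zg\|^\ell_{L^\ell(B_{r+2\varrho})}\,dz.
$$
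\end{lemma}

\begin{proof}
If $|z|\le\varrho/16$, write $\tau_zg(x)=\tau_{z+z'}g(x)-\tau_{z'}g(x+z)$ and average over $z'\in B_{\varrho/16}(\varrho e)$. Both $z'$ and $z+z'$ lie in $Z$. A translation of length at most $\varrho$ is a sum of sixteen such steps.
\end{proof}

The next lemma is the basis of the paper.

\begin{lemma}[Telescoping]\label{tel}
Let $g\in W^{1,1}(B_{r+4\delta})$ and $|e|=1$, and let $G:\R\to\R$ be continuous and monotone. Suppose that
$$\|\tau_zG(\partial_e^\varrho g)\|_{L^\ell(B_{r+\delta})}\le\omega(\varrho)\qquad\text{whenever }|z|\le\varrho\le\delta.$$
Then
$$\|\tau_zG(\partial_eg)\|_{L^\ell(B_r)}\le2\sum_{j\ge0}\omega(2^{-j}|z|)\qquad\text{for }0<|z|\le\delta.$$
\end{lemma}

\begin{proof}
The number $\partial_e^{2\varrho}g(x)$ is the average of $\partial_e^\varrho g(x)$ and $\partial_e^\varrho g(x+\varrho e)$. By monotonicity,
$$|G(\partial_e^{2\varrho}g)-G(\partial_e^\varrho g)|\le|\tau_{\varrho e}G(\partial_e^\varrho g)|.$$
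Let $\varrho=|z|$. Along a subsequence, $\partial_e^{2^{-j}\varrho}g\to\partial_eg$ almost everywhere. Summation and Fatou's lemma give
$$\|G(\partial_eg)-G(\partial_e^\varrho g)\|_{L^\ell(B_{r+\delta})}\le\sum_{j\ge1}\omega(2^{-j}\varrho).$$
The triangle inequality and the hypothesis at scale $\varrho$ finish the proof.
\end{proof}

\subsection{Two reductions}

From here to the end of Section \ref{sec6}, the hypotheses of Theorem \ref{thm2} are in force. Since $u$ is bounded, the two powers can be replaced by a single one.

\begin{lemma}\label{red}
There are numbers $\ell,\mu,\nu$, depending only on $s,t,p,q,\alpha$, such that $\ell>1$ and
\begin{equation}\label{exp}
\ell-1<\mu\le\nu<\min\{\ell,\mu+\alpha\},
\end{equation}
with the following property. After $\sA$ is modified for $|\xi|>8M$, we have for $|z|\le1$ and all $\xi$ that
\begin{gather}
\xi\mapsto\sA(x,z,\xi)-c|z|^{-\mu}J_\ell(\xi)\quad\text{is nondecreasing},\label{R1}\\
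|\sA(x,z,\xi)|+\frac{|\sA(x+h,z,\xi)-\sA(x,z,\xi)|}{|h|^\alpha}\le C(|z|+|\xi|)^{\ell-1}|z|^{-\nu}.\label{R2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mu=sp$. If $tq<p$, take $\ell=p$ and $\nu=\max\{sp,tq\}$. If $tq\ge p$, take
$$tq<\ell<\min\{q,sp+\alpha\},\qquad \nu=\max\{tq,\ell-p+sp\}.$$
In both cases $p\le\ell\le q$, and \eqref{exp} follows from $(H_1)$, $(H_2)$ and $\alpha\le1$.

For $|\xi|\le8M$ we have $|\xi|^{p-2}\ge c|\xi|^{\ell-2}$ and $|\xi|^{q-1}\le C|\xi|^{\ell-1}$. Moreover,
$$|\xi|^{p-1}|z|^{-sp}\le(|z|+|\xi|)^{\ell-1}|z|^{-(\ell-p+sp)}.$$
This gives \eqref{R1} and \eqref{R2} in that range. Let $T$ be the projection onto $[-8M,8M]$. The function $\sA(x,z,T\xi)+|z|^{-\mu}(J_\ell(\xi)-J_\ell(T\xi))$ has both properties for all $\xi$.
\end{proof}

We use the modified $\sA$, and its primitive $\sF$, whenever $|z|\le1$. The modification does not affect \eqref{min} below, where all arguments are at most $6M$ in size. We fix
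\begin{equation}\label{gam}
\gamma=\min\{\mu+\alpha-\nu,\ \mu+1-\ell\}\in(0,1].
\end{equation}

Next we discard the long interactions.

\begin{lemma}\label{loc}
Let $0<\delta\le1/2$. If $\varphi$ is supported in $B_{2-2\delta}$ and $|\varphi|\le2M$, then
\begin{equation}\label{min}
\iint_{|z|<\delta}\bigl[\sF(\tau_zu+\tau_z\varphi)-\sF(\tau_zu)\bigr]\dm\ge-C\delta^{-N}\int|\varphi|\,dx.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in B_{2-2\delta}$ and $|y|\ge2$ we have $|x-y|\ge\delta|y|$. Hence \eqref{M} gives
$$\int_{|x-y|\ge\delta}\Gamma\bigl(|x-y|,|u(y)|+5M\bigr)\frac{dy}{|x-y|^d}\le C\delta^{-N}.$$
By $(A_2)$, the pairs with $|z|\ge\delta$ contribute at most $C\delta^{-N}\int|\varphi|$ in Definition \ref{def1}. The same bound holds for $|\int f\varphi|$.
\end{proof}

\section{Key estimates toward Lipschitz continuity}\label{sec3}

A translate of $u$ need not have finite energy, so it cannot yet be used in a test function. We first remove this obstruction. For $\theta\in[0,1]$, consider the property
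\begin{equation}\tag{$P_\theta$}
\|\tau_hu\|_{L^\ell(B_r)}\le C(r)|h|^\theta\qquad\text{for all }r<2,\ |h|<\tfrac12(2-r),
\end{equation}
where $C(r)$ depends only on $r$ and universal constants. Clearly $(P_0)$ holds.

\begin{lemma}\label{first}
Property $(P_{\theta_0})$ holds for some universal $\theta_0\in(\nu/\ell,1]$.
\end{lemma}

\begin{proof}
Fix $r<2$ and put $\delta=(2-r)/100$. In this proof, constants may depend on $r$, and double integrals are taken over $|z|<\delta$. Let $\eta=\zeta^\ell$, where $\zeta$ is a cut-off between $B_{r+4\delta}$ and $B_{r+5\delta}$. Then $|\tau_z\eta|^\ell\le C|z|^\ell\bar\eta^{\,\ell-1}$. We write $\|\cdot\|$ for the norm of $L^\ell(B_{r+10\delta})$.

\emph{Step 1: a comparison inequality.} Let $|g|\le M$ and $\eps\in(0,1]$, and set
$$v=u+\eta\bigl((1-\eps)g-u\bigr).$$
Where $\bar\eta>0$, we have
$$
\tau_zv=(1-\bar\eta)\tau_zu+\bar\eta(1-\eps)\tau_zg+\bar\eta\eps Y,\qquad
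|Y|\le\frac{|\tau_z\eta|}{\bar\eta}\Bigl(M+\frac{\overline{|g-u|}}\eps\Bigr).
$$
Elsewhere $\tau_zv=\tau_zu$. By convexity and \eqref{R2},
$$
\sF(\tau_zv)-\sF(\tau_zu)\le\bar\eta\bigl[\sF(\tau_zg)-\sF(\tau_zu)\bigr]
+C|z|^{\ell-\nu}\bigl(\eps+\eps^{1-\ell}\,\overline{|g-u|}^{\,\ell}\bigr)\mathbf 1_{\{\bar\eta>0\}}.
$$
On the other hand, \eqref{R1} implies
$$
\sF\Bigl(\frac{\xi+\xi'}2\Bigr)\le\frac{\sF(\xi)+\sF(\xi')}2-c(|\xi|+|\xi'|)^{\ell-2}|\xi-\xi'|^2|z|^{-\mu}.
$$
We apply \eqref{min} with $\varphi=(v-u)/2$. Since $\nu<\ell$ and $\int|v-u|\le C(\eps+\|g-u\|)$, we obtain
\begin{equation}\label{comp}
c\,\mathcal D+\iint\bar\eta\,\sF(\tau_zu)\dm\le\iint\bar\eta\,\sF(\tau_zg)\dm+C\bigl(\eps+\eps^{1-\ell}\|g-u\|^\ell\bigr),
\end{equation}
where
$$\mathcal D=\iint(|\tau_zu|+|\tau_zv|)^{\ell-2}|\tau_z(u-v)|^2|z|^{-\mu}\dm.$$
The choice $g=0$, $\eps=1$ bounds $\iint\bar\eta\,\sF(\tau_zu)\dm$. As $r<2$ is arbitrary, we get a bound for the energy of $u$ on every smaller ball.

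\emph{Step 2: mollification.} Assume $(P_\theta)$ with $0\le\theta<\nu/\ell$. Let $0<\varrho\le\delta/2$, and let $g=u*\phi_\varrho$ for a standard even mollifier supported in $B_\varrho$. Then
\begin{equation}\label{mol}
\|g-u\|\le C\varrho^\theta,\qquad\|\tau_zg\|\le C\min\{|z|^\theta,|z|\varrho^{\theta-1}\}.
\end{equation}
For fixed $(x,z)$, the function
$$\xi\mapsto\operatorname{sign}(\xi)\inf_{|y|\le\varrho}|\sA(x+y,z,\xi)|$$
is nondecreasing. Its primitive $\sF_-$, with $\sF_-(0)=0$, is therefore convex. It lies below $\sF(x+y,z,\cdot)$ for every $|y|\le\varrho$, and by \eqref{R2},
$$\sF(x,z,\xi)\le\sF_-(\xi)+C\varrho^\alpha(|z|+|\xi|)^\ell|z|^{-\nu}.$$
Jensen's inequality for $\sF_-$ yields
$$
\sF(x,z,\tau_zg(x))\le\int\sF\bigl(x+y,z,\tau_zu(x+y)\bigr)\phi_\varrho(y)\,dy+C\varrho^\alpha(|z|+|\tau_zg(x)|)^\ell|z|^{-\nu}.
$$
Multiply by $\bar\eta$ and integrate. In the first term we move the mollifier onto $\bar\eta$ and use the energy bound of Step 1. In the second we use \eqref{mol}. This gives
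$$
\iint\bar\eta\,\sF(\tau_zg)\dm\le\iint\bar\eta\,\sF(\tau_zu)\dm+C\varrho+C\varrho^{\alpha+\theta\ell-\nu}.
$$
We take $\eps=\varrho^\theta$ in \eqref{comp}. By \eqref{gam},
\begin{equation}\label{Dsmall}
\mathcal D\le C\bigl(\varrho^{\alpha+\theta\ell-\nu}+\varrho^\theta\bigr)\le C\varrho^{\theta\ell-\mu+\gamma}.
\end{equation}

\emph{Step 3: improvement.} On $B_{r+4\delta}$ we have $v=(1-\eps)g$. Restrict $\mathcal D$ to $x\in B_{r+2\varrho}$ and $z\in B_{\varrho/8}(\varrho e)$, for some unit vector $e$. By \eqref{Dsmall}, \eqref{cs}, \eqref{mol} and Lemma \ref{avg},
$$\|\tau_h(u-v)\|_{L^\ell(B_r)}\le C\varrho^{\theta+\gamma/(2\ell)}\qquad\text{for }|h|\le\varrho.$$
Consequently,
$$\|\tau_hu\|_{L^\ell(B_r)}\le C\varrho^{\theta+\gamma/(2\ell)}+C|h|\varrho^{\theta-1}.$$
For small $|h|$, choose $\varrho=|h|^{1-\vartheta}$ with $\vartheta=\gamma/(8\ell)$. The right side is then at most $C|h|^{\theta+\vartheta(1-\nu/\ell)}$. For the remaining $h$, such a bound follows from $|u|\le M$. Thus $(P_\theta)$ improves by a fixed amount whenever $\theta<\nu/\ell$. Starting from $(P_0)$, we pass $\nu/\ell$ in finitely many steps; if an iterate equals $\nu/\ell$, we lower it slightly before the last step.
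\end{proof}

By Lemma \ref{first}, the function $(|z|+|\tau_zu|)^\ell|z|^{-\nu}$ is locally $\mathfrak m$-integrable. We may therefore differentiate \eqref{min} along bounded functions $\pm\varphi$ with $\iint_{|z|<\delta}|\tau_z\varphi|^\ell|z|^{-\nu}\dm<\infty$. Applying the resulting inequality to $\varphi(\cdot-h)-\varphi$ gives
\begin{equation}\label{diff}
\biggl|\iint_{|z|<\delta}\bigl[\sA(x+h,z,\tau_zu(x+h))-\sA(x,z,\tau_zu(x))\bigr]\tau_z\varphi\dm\biggr|\le\frac C{\delta^N}\int|\varphi|\,dx,
\end{equation}
for all such $\varphi$ supported in $B_{2-3\delta}$ and all $|h|\le\delta$.

In the next lemma it is essential that the constant grows only polynomially in $m$.

\begin{lemma}\label{key}
Let $m\ge\ell$, $\theta\in[\theta_0,1]$, $K\ge1$ and $r+20\delta\le2$. Suppose that
$$\|\tau_hu\|_{L^m(B_{r+10\delta})}\le K|h|^\theta\qquad\text{for }|h|\le\delta.$$
Let $G(\xi)=|\xi|^{m/\ell-1}\xi$. Then, for $|z|\le|h|\le\delta/2$,
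$$
\|\tau_zG(\tau_hu)\|^\ell_{L^\ell(B_r)}\le C\Bigl(\frac m\delta\Bigr)^NK^m|h|^{\theta m+\gamma/2}.
$$
\end{lemma}

\begin{proof}
Put $w=\tau_hu$ and $\psi(\xi)=|\xi|^{m-\ell}\xi$. Let $\eta$ be a cut-off between $B_{r+3\delta}$ and $B_{r+4\delta}$. By Lemma \ref{first}, $\varphi=\eta\psi(w)$ is admissible in \eqref{diff}. Define
$$
V=|\tau_zu(x)|+|\tau_zu(x+h)|,\qquad U=|z|+V,\qquad W=\max\{|w(x)|,|w(x+z)|\}.
$$
For $|z|<\delta$, the norms in $L^m(B_{r+5\delta})$ satisfy $\|U\|\le CK|z|^\theta$ and $\|W\|^m\le2K^m|h|^{\theta m}$. H\"older's inequality gives, for $j\in\{\ell-1,\ell\}$,
\begin{equation}\label{hol}
\int_{B_{r+5\delta}}U^jW^{m-j}\,dx\le CK^m|z|^{\theta j}|h|^{\theta(m-j)},
\end{equation}
with $C$ independent of $m$.

The differences $\tau_z\psi(w)$ and $\tau_zw$ have the same sign, and
$$\tfrac12W^{m-\ell}|\tau_zw|\le|\tau_z\psi(w)|\le mW^{m-\ell}\min\{U,2W\}.$$
We write $\tau_z\varphi=\bar\eta\,\tau_z\psi(w)+\overline{\psi(w)}\,\tau_z\eta$. In the part of \eqref{diff} containing the first summand, we replace $\sA(x+h,z,\cdot)$ by $\sA(x,z,\cdot)$. Using \eqref{R1} and \eqref{R2}, we obtain
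\begin{equation}\label{ener}
\iint_{|z|<\delta}\bar\eta\,W^{m-\ell}V^{\ell-2}|\tau_zw|^2|z|^{-\mu}\dm\le C(I_1+I_2+I_3).
\end{equation}
Here, with $x\in B_{r+5\delta}$ and $|z|<\delta$,
\begin{align*}
I_1&=m|h|^\alpha\iint U^{\ell-1}W^{m-\ell}\min\{U,2W\}\,|z|^{-\nu}\dm,\\
I_2&=\delta^{-1}\iint U^{\ell-1}W^{m-\ell+1}|z|^{1-\nu}\dm,\qquad
I_3=\delta^{-N}\int|w|^{m-\ell+1}\,dx.
\end{align*}
In $I_1$ we use \eqref{hol} with $j=\ell$ for $|z|<|h|$, and with $j=\ell-1$ for $|z|\ge|h|$. Since $\theta\ell\ge\theta_0\ell>\nu$ and $\theta(\ell-1)\le\ell-1<\nu$, both parts are dominated by $|z|\approx|h|$. Hence
$$I_1\le CmK^m|h|^{\theta m+\alpha-\nu}.$$
Since $\theta(\ell-1)+1\ge\theta_0\ell>\nu$, the $z$-integral in $I_2$ converges, and
$$I_2+I_3\le C\delta^{-N}K^m|h|^{\theta(m-\ell+1)}.$$
By \eqref{gam}, the right side of \eqref{ener} is at most $Cm\delta^{-N}K^m|h|^{\theta m-\mu+\gamma}$.

Let $Z=B_{|h|/8}(h)$. We restrict \eqref{ener} to $B_{r+\delta}\times Z$, where $\bar\eta=1$. We then apply \eqref{cs} with the weight $W^{m-\ell}$, and \eqref{hol} with $j=\ell$. This gives
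$$
\fint_Z\int_{B_{r+\delta}}W^{m-\ell}|\tau_zw|^\ell\,dx\,dz\le Cm\delta^{-N}K^m|h|^{\theta m+\gamma/2}.
$$
Finally, $|\tau_zG(w)|^\ell\le m^\ell W^{m-\ell}|\tau_zw|^\ell$, and Lemma \ref{avg} completes the proof.
\end{proof}

\section{Lipschitz regularity}\label{sec4}

\begin{lemma}\label{sob}
Property $(P_1)$ holds. In particular, $\|\nabla u\|_{L^\ell(B_r)}\le C(r)$ for every $r<2$.
\end{lemma}

\begin{proof}
Assume $(P_\theta)$ with $\theta\ge\theta_0$. Lemma \ref{key} with $m=\ell$ gives
$$\|\tau_h\tau_hu\|_{L^\ell(B_r)}\le C(r)|h|^{\theta'}$$
for small $|h|$ and every $\theta'\le\theta+\gamma/(2\ell)$. We have
$$\partial_e^{2\varrho}u-\partial_e^\varrho u=\frac{\tau_{\varrho e}\tau_{\varrho e}u}{2\varrho}.$$
Summing over the dyadic scales between $\varrho$ and a fixed scale, we obtain $(P_{\min\{\theta',1\}})$ whenever $\theta'\ne1$. Finitely many steps lead from $(P_{\theta_0})$ to $(P_1)$.
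\end{proof}

\begin{proposition}\label{moser}
There is a universal $\chi>1$ with the following property. If $m\ge\ell$, $1\le r<r'<2$ and $\nabla u\in L^m(B_{r'})$, then
$$
\|\nabla u\|_{L^{m\chi}(B_r)}\le\Bigl(\frac{Cm}{r'-r}\Bigr)^{N/m}\max\{1,\|\nabla u\|_{L^m(B_{r'})}\}.
$$
\end{proposition}

\begin{proof}
Let $K$ be the maximum on the right, and let $\delta=(r'-r)/100$. Lemma \ref{key} applies on $B_{r+4\delta}$ with $\theta=1$ and with this same $K$. Since $G$ is homogeneous of degree $m/\ell$, it gives
\begin{equation}\label{scale}
\|\tau_zG(\partial_e^\varrho u)\|^\ell_{L^\ell(B_{r+4\delta})}\le C(m/\delta)^NK^m\varrho^{\gamma/2}\qquad\text{for }|z|\le\varrho\le\delta/2,
\end{equation}
for every unit vector $e$. By Lemma \ref{tel},
$$
\|\tau_zG(\partial_eu)\|^\ell_{L^\ell(B_{r+2\delta})}\le C(m/\delta)^NK^m|z|^{\gamma/2}\qquad\text{for }|z|\le\delta/2.
$$
Also $\|G(\partial_eu)\|^\ell_{L^\ell(B_{r'})}\le K^m$. The embedding \eqref{emb}, with exponent $\gamma/(2\ell)$, yields
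$$\int_{B_r}|\partial_eu|^{m\chi}\,dx\le\bigl(C(m/\delta)^NK^m\bigr)^\chi.$$
We now average over $e$. For $n\ge1$ and $\xi\in\R^d$,
$$\fint_{\mathbb S^{d-1}}|\xi\cdot e|^n\,de\ge c(d)\,n^{-d}|\xi|^n,$$
as one sees by restricting the integral to $|e-\xi/|\xi||\le1/(2n)$. Taking $n=m\chi$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $m_j=\ell\chi^j$, $r_j=\frac74+2^{-j-3}$ and $K_j=\max\{1,\|\nabla u\|_{L^{m_j}(B_{r_j})}\}$. Lemma \ref{sob} gives $K_0\le C$. By Proposition \ref{moser},
$$K_{j+1}\le C^{(j+1)\chi^{-j}}K_j.$$
Since $\sum_j(j+1)\chi^{-j}<\infty$, the sequence $K_j$ is bounded by a universal constant.
\end{proof}

\section{Improvement of gradient bounds}\label{sec5}

We now assume $(A_4)$ and $(H_3)$ as well. Let $\lambda_0\ge1$ be a universal Lipschitz bound for $u$ in $B_{7/4}$, and put
$$\sigma=sp-p+2\in(1,2),\qquad\gamma_1=\min\{\alpha,\sigma-1\}.$$
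If $|z|\le1$ and $|\xi|\le2\lambda_0|z|$, then $(H_3)$ gives
$$\Gamma(|z|,\xi)\le C|\xi|^{p-1}|z|^{-sp}\le C|z|^{1-\sigma}.$$

For $x_0\in B_1$, $0<r\le1/32$ and $\lambda>0$, define
$$U(x)=\frac{u(x_0+rx)}{\lambda r},\qquad R=\frac1{8r},\qquad \eps=C_*\lambda^{1-p}r^{\gamma_1},$$
where $C_*$ is a sufficiently large universal constant. Let $|e|=1$, $0<\varrho\le1$ and $w=\partial_e^\varrho U$. We take $\delta=1/8$ and $h=r\varrho e$ in \eqref{diff}. We replace $\sA(x+h,z,\cdot)$ by $\sA(x,z,\cdot)$ using $(A_3)$, write the remaining difference as a multiple of $\tau_z\tau_hu$, and rescale. For Lipschitz $\varphi$ supported in $B_1$, the result is
\begin{equation}\label{lin}
\biggl|\iint_{|z|<R}b\,\frac{\tau_zw\,\tau_z\varphi}{|z|^\sigma}\dm\biggr|
\le\eps\varrho^{\alpha-1}\iint_{|z|<R}\frac{|\tau_z\varphi|}{|z|^{\sigma-1}}\dm+\frac\eps\varrho\int|\varphi|\,dx.
\end{equation}
By $(A_2)$ and $(A_4)$, the coefficient satisfies
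\begin{equation}\label{b}
b(x,z)\approx\Bigl(\frac{|\tau_zU(x)|+|\tau_zU(x+\varrho e)|}{|z|}\Bigr)^{p-2},
\end{equation}
with universal constants that do not depend on $r$ and $\lambda$.

Throughout this section we assume that $U$ is \emph{normalized}, meaning that
\begin{equation}\label{norm}
|\nabla U|\le1\ \text{ in }B_1,\qquad|\nabla U(y)|\le4|y|^{(\sigma-1)/p}\ \text{ for }1\le|y|<2R.
\end{equation}
For pairs with an endpoint in $B_1$, it follows that $b\le C$ if $|z|\le1$, and $b|z|^{-\sigma}\le C|z|^{-1}$ if $|z|\ge1$.

Fix a unit vector $e$, and put
$$v=\partial_eU,\qquad\mathcal H(k)=\operatorname*{ess\,sup}_{B_1}(v-k)_++\int_{B_{2R}\setminus B_1}\frac{(v(y)-k)_+}{|y|^{d+1}}\,dy.$$
We call an interval $I\subset[-4,4]$ \emph{nondegenerate} if at least one of the following holds:
\begin{itemize}
\item[(a)] $I$ does not meet $(-\frac14,\frac14)$;
\item[(b)] $\partial_{e_0}U\ge\frac12$ in $B_1$ for some unit vector $e_0$.
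\end{itemize}

\begin{lemma}[Level set inequality]\label{level}
Let $-4\le k<k'<k''\le4$, with $[k',k'']$ nondegenerate, and let
$$G(\xi)=\min\{(\xi-k')_+,\,k''-k'\}.$$
Let $\frac14\le r_1<r_2\le\frac78$ and $\delta=(r_2-r_1)/100$. Then, for $|z|\le\delta$,
$$
\|\tau_zG(v)\|^2_{L^2(B_{r_1})}\le\frac C{\delta^2}\bigl(\mathcal H(k')^2|z|^\sigma+\eps|z|^{\gamma_1}\bigr)\frac1{k'-k}\int_{B_{r_2}}(v-k)_+\,dx.
$$
\end{lemma}

\begin{proof}
Let $\varrho\le\delta$, $w=\partial_e^\varrho U$ and $g=(w-k')_+$. Let $\eta$ be a cut-off between $B_{r_1+6\delta}$ and $B_{r_1+7\delta}$, and put $S=\{g>0\}\cap B_{r_1+7\delta}$. Since $w$ is an average of translates of $v$, Jensen's inequality gives
\begin{equation}\label{jen}
(w(y)-l)_+\le\int_0^1\bigl(v(y+\theta\varrho e)-l\bigr)_+\,d\theta\qquad(l\in\R)
\end{equation}
for almost every $y$. In particular,
\begin{equation}\label{S}
|S|\le\frac1{k'-k}\int_{B_{r_2}}(v-k)_+\,dx.
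\end{equation}

We test \eqref{lin} with $\varphi=\eta^2g$ and use
$$\tau_zw\,\tau_z\varphi\ge\tau_zg\,\tau_z\varphi=|\tau_z(\eta g)|^2-g(x)g(x+z)|\tau_z\eta|^2.$$
The last term vanishes unless one endpoint lies in $S$. At that endpoint $g\le\mathcal H(k')$. We integrate in the other endpoint, using \eqref{jen} and the upper bounds for $b$, to get
$$\iint_{|z|<R}b\,g(x)g(x+z)|\tau_z\eta|^2|z|^{-\sigma}\dm\le C\delta^{-2}\mathcal H(k')^2|S|.$$
Next, $|\varphi|\le C$ and $|\nabla\varphi|\le C/\varrho$. Thus $|\tau_z\varphi|\le C\min\{1,|z|/\varrho\}$, and this difference also vanishes unless one endpoint lies in $S$. Since $1<\sigma<2$, the right side of \eqref{lin} is at most $C\eps(\varrho^{\alpha-\sigma}+\varrho^{-1})|S|$. Altogether,
\begin{equation}\label{cacc}
\varrho^\sigma\iint_{|z|<R}b\,|\tau_z(\eta g)|^2|z|^{-\sigma}\dm\le C\delta^{-2}\bigl(\mathcal H(k')^2\varrho^\sigma+\eps\varrho^{\gamma_1}\bigr)|S|.
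\end{equation}

Let $Z=B_{\varrho/8}(\varrho e)$ in case (a), and $Z=B_{\varrho/8}(\varrho e_0)$ in case (b). We claim that
\begin{equation}\label{coer}
|\tau_zG(w)(x)|^2\le Cb(x,z)|\tau_zg(x)|^2\qquad\text{for }x\in B_{r_1+3\delta},\ z\in Z.
\end{equation}
Since $|\tau_zG(w)|\le|\tau_zg|$, it suffices to show that $b\ge c$ whenever the left side is nonzero.

In case (b), we have $\tau_zU(x)\ge\varrho/2-\varrho/8$, and \eqref{b} applies. In case (a), $G(w(x))\ne G(w(x+z))$ forces $|w(x)|>\frac14$ or $|w(x+z)|>\frac14$. Since $|\nabla U|\le1$,
$$
|\tau_zU(x)|\ge\varrho|w(x)|-\frac\varrho8,\qquad|\tau_zU(x+\varrho e)|\ge\varrho|w(x+z)|-\frac\varrho8.
$$
One of these quantities is at least $\varrho/8$, so again $b\ge c$. This proves \eqref{coer}.

By \eqref{coer} and Lemma \ref{avg}, the right side of \eqref{cacc} bounds $c\|\tau_zG(w)\|^2_{L^2(B_{r_1+\delta})}$ for all $|z|\le\varrho$. Now \eqref{S} and Lemma \ref{tel} give the result.
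\end{proof}

\begin{lemma}\label{small}
For every $C_0\ge1$ there is $\kappa_0>0$, depending on $C_0$ and universal constants, with the following property. Suppose that $H>0$, that $[k_0,k_0+H]$ is nondegenerate, and that
$$\mathcal H(k_0)\le C_0H,\qquad\eps\le H^2,\qquad|\{v>k_0\}\cap B_{3/4}|\le\kappa_0.$$
Then $v\le k_0+H$ almost everywhere in $B_{1/4}$.
\end{lemma}

\begin{proof}
Set $k_j=k_0+(1-2^{-j})H$, $r_j=\frac14+2^{-j-1}$ and $Y_j=|\{v>k_{2j}\}\cap B_{r_j}|$. We apply Lemma \ref{level} with the levels $k_{2j},k_{2j+1},k_{2j+2}$ and the radii $(r_j+r_{j+1})/2$ and $r_j$. Note that
$$\int_{B_{r_j}}(v-k_{2j})_+\le C_0HY_j,\qquad\int_{B_{r_j}}G(v)^2\le H^2Y_j.$$
Since $\sigma\ge\gamma_1$, the embedding \eqref{emb} with $\ell=2$ and exponent $\gamma_1/2$ gives
$$(k_{2j+2}-k_{2j+1})^2Y_{j+1}^{1/\chi}\le C(C_0)\,2^{Nj}H^2Y_j$$
for a universal $\chi>1$. Hence $Y_{j+1}\le C(C_0)2^{Nj}Y_j^\chi$. By the geometric convergence lemma \cite[Lemma 7.1]{Giu03}, $Y_j\to0$ if $Y_0$ is small enough.
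\end{proof}

\begin{lemma}\label{osc}
For every $\kappa>0$ there is $\vartheta\in(0,1)$, depending on $\kappa$ and universal constants, with the following property. Let $|\mathsf M|\le1$ and $0<\omega\le1$, with $[\mathsf M-\omega,\mathsf M]$ nondegenerate. Suppose that $v\le\mathsf M$ in $B_1$ and that
$$\mathcal H(\mathsf M)\le\vartheta\omega,\qquad\eps\le\vartheta\omega^2,\qquad|\{v\le\mathsf M-\omega\}\cap B_{3/4}|\ge\kappa.$$
Then $v\le\mathsf M-\vartheta\omega$ almost everywhere in $B_{1/4}$.
\end{lemma}

\begin{proof}
Let $J$ be a large integer, and suppose that $\vartheta\le2^{-J}$. Put $H_j=2^{-j}\omega$. Then $\mathcal H(\mathsf M-H_j)\le CH_j$ for $0\le j\le J$. The sets
$$D_j=\{\mathsf M-H_j<v<\mathsf M-H_{j+1}\}\cap B_{3/4},\qquad0\le j<J,$$
are disjoint. We fix $j$ with $|D_j|\le C/J$, and define
$$g=\min\Bigl\{\frac{(v-\mathsf M+H_j)_+}{H_{j+1}},1\Bigr\}.$$
Apply Lemma \ref{level} with the levels $\mathsf M-2H_j$, $\mathsf M-H_j$, $\mathsf M-H_{j+1}$ and the radii $\frac34,\frac78$. For small $|z|$, it gives
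$$\|\tau_zg\|^2_{L^2(B_{3/4})}\le C\bigl(|z|^\sigma+4^J\vartheta\bigr).$$
If $x$ and $x+z$ both lie in $B_{3/4}\setminus D_j$, then $|\tau_zg|=|\tau_zg|^2$. Therefore
$$\int_{B_{3/4}\cap(B_{3/4}-z)}|\tau_zg|\,dx\le C\bigl(|z|^\sigma+4^J\vartheta+J^{-1}\bigr).$$
We divide the segment between two points of $B_{3/4}$ into $n$ equal parts, with $n$ large. Since $g=0$ on a subset of $B_{3/4}$ of measure at least $\kappa$,
\begin{align*}
\kappa\,|\{v\ge\mathsf M-H_{j+1}\}\cap B_{3/4}|&\le\iint_{B_{3/4}\times B_{3/4}}|g(x)-g(y)|\,dx\,dy\\
&\le C\bigl(n^{1-\sigma}+n4^J\vartheta+nJ^{-1}\bigr).
\end{align*}
As $\sigma>1$, we can make the right side arbitrarily small by choosing first $n$, then $J$, and then $\vartheta$. Lemma \ref{small} now applies with $k_0=\mathsf M-H_{j+1}$, $H=H_{j+2}$ and a universal $C_0$, provided also $\vartheta\le4^{-J-1}$. It gives $v\le\mathsf M-H_{j+2}\le\mathsf M-\vartheta\omega$ in $B_{1/4}$.
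\end{proof}

\section{H\"older continuity of the gradient}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first fix the constants. By \eqref{norm}, there is a universal $C_0$ such that $\mathcal H(-3/4)\le C_0/4$ for every normalized $U$ and every direction. Let $\kappa_0$ be the corresponding constant in Lemma \ref{small}. Let $\vartheta$ be given by Lemma \ref{osc} for $\kappa=\min\{\kappa_0,|B_{3/4}|/2\}$. Choose $\beta>0$ so small that
$$
\beta(p+1)\le\gamma_1,\qquad4^{-\beta}\ge1-\frac\vartheta4,\qquad\int_{|y|>1}\frac{(4|y|)^\beta-1}{|y|^{d+1}}\,dy\le\frac\vartheta4.
$$
For $j\in\mathbb Z$, put $r_j=4^{-j}r_0$ and $\lambda_j=4^{-j\beta}\lambda_0$. We take $r_0\le1/32$ so small that
\begin{equation}\label{epsj}
C_*\lambda_j^{1-p}r_{j+i}^{\gamma_1}\le\frac\vartheta{16}\,4^{-2i\beta}\qquad\text{for all }i,j\ge0.
\end{equation}
Fix $x_0\in B_1$, and write $B^i=B_{r_i}(x_0)\cap B_{7/4}$.

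\emph{Step 1: reduction of the gradient norm.} Suppose that, for some $j\ge0$,
\begin{equation}\label{ind}
|\nabla u|\le\lambda_i\ \text{ in }B^i\qquad\text{for all integers }i\le j.
\end{equation}
This is true for $j=0$. Let $U$ be the rescaling with parameters $(r_j,\lambda_j)$. Then $|\nabla U|\le1$ in $B_1$ and $|\nabla U(y)|\le(4|y|)^\beta$ for $1\le|y|<2R$. Thus $U$ is normalized, and $\eps\le\vartheta/16$.

Assume first that $|\{\partial_eU\le\frac34\}\cap B_{3/4}|\ge\kappa_0$ for every unit vector $e$. Lemma \ref{osc} applies with $\mathsf M=1$ and $\omega=\frac14$, by condition (a). It gives $\partial_eU\le1-\vartheta/4\le4^{-\beta}$ in $B_{1/4}$ for every $e$. Hence \eqref{ind} holds for $j+1$, and we repeat this step.

Otherwise, there is $e_0$ with $|\{\partial_{e_0}U\le\frac34\}\cap B_{3/4}|<\kappa_0$. We apply Lemma \ref{small} in the direction $-e_0$, with $k_0=-\frac34$ and $H=\frac14$. Condition (a) holds again, and we obtain
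\begin{equation}\label{nd}
\partial_{e_0}u\ge\lambda_j/2\qquad\text{in }B^{j+1}.
\end{equation}
In this case we stop and pass to Step 2.

\emph{Step 2: reduction of the oscillation.} Assume \eqref{ind} and \eqref{nd}, and fix a unit vector $e$. We construct nested closed intervals $I_i$, $i\in\mathbb Z$, of length $2\cdot4^{-i\beta}$, such that $\partial_eu/\lambda_j\in I_i$ almost everywhere in $B^{j+1+i}$. For $i\le0$, we may take $I_i=[-4^{-i\beta},4^{-i\beta}]$ by \eqref{ind}.

Suppose that the intervals have been constructed up to some $i\ge0$. Let $U$ be the rescaling with parameters $(r_{j+1+i},\lambda_j)$. It is normalized by \eqref{ind}, and it satisfies condition (b) by \eqref{nd}. Write $I_i=[\mathsf M-2\omega,\mathsf M]$, where $\omega=4^{-i\beta}$. Replacing $e$ by $-e$ and reflecting the intervals if necessary, we may assume that $\partial_eU\le\mathsf M-\omega$ on at least half of $B_{3/4}$. Since the intervals are nested,
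$$(\partial_eU(y)-\mathsf M)_+\le2\omega\bigl((4|y|)^\beta-1\bigr)\qquad\text{for }1\le|y|<2R.$$
Hence $\mathcal H(\mathsf M)\le\vartheta\omega$. Also $\eps\le\vartheta\omega^2$ by \eqref{epsj}. Lemma \ref{osc} confines $\partial_eU$ on $B_{1/4}$ to a subinterval of $I_i$ of length $2\omega-\vartheta\omega\le2\omega4^{-\beta}$. This defines $I_{i+1}$.

Whether or not Step 1 stops, the essential oscillation of $\partial_eu$ on $B_{r_n}(x_0)$ is at most $8\lambda_n$ for all $n\ge0$. Since $x_0\in B_1$ and $e$ are arbitrary, this bound and Theorem \ref{thm2} give $\|u\|_{C^{1,\beta}(B_1)}\le C$.
\end{proof}

Corollary \ref{cor} follows by translation and scaling, because \eqref{dp} satisfies $(A_1)$--$(A_4)$ under its hypotheses.

\section{The local case}\label{sec7}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $\gamma=p+\alpha-q>0$. Constants now depend on $d,p,q,\alpha,\Lambda$ and $M$, and in Step 1 also on the radius.

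\emph{Step 1: $\nabla u\in L^q_{\rm loc}$.} Fix $r<2$. Let $\eta=\zeta^q$, where $\zeta$ is a cut-off that equals $1$ on $B_r$ and is supported in $B_{r'}$, $r'=(r+2)/2$. For $g\in W^{1,q}(B_{r'})$ with $|g|\le M$ and $\eps\in(0,1]$, let $v=u+\eta((1-\eps)g-u)$. Then
$$
\nabla v=(1-\eta)\nabla u+\eta(1-\eps)\nabla g+\eta\eps Y,\qquad\eta|Y|^q\le C\bigl(1+\eps^{-q}|g-u|^q\bigr).
$$
We compare $u$ with $(u+v)/2$, as in the proof of \eqref{comp}. With
$$\mathcal D=\int(|\nabla u|+|\nabla v|)^{p-2}|\nabla(u-v)|^2\,dx,$$
this gives
\begin{equation}\label{comploc}
c\,\mathcal D+\int\eta\,\Phi(x,\nabla u)\le\int\eta\,\Phi(x,\nabla g)+C\bigl(\eps+\eps^{1-q}\|g-u\|^q_{L^q(B_{r'})}\bigr).
\end{equation}
The choice $g=0$, $\eps=1$ bounds the energy locally. Since $\Phi(x,\xi)\ge\Lambda^{-1}|\xi|^p$, it also bounds $\nabla u$ in $L^p_{\rm loc}$.

Suppose that $\nabla u$ is bounded in $L^m_{\rm loc}$, where $p\le m<q$. Take $g=u*\phi_\varrho$ with $\varrho$ small. Then $|\nabla g|\le C/\varrho$ and $\|g-u\|^q_{L^q(B_{r'})}\le C\varrho^m$. With $\xi=\nabla g(x)$, convexity gives
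$$\Phi(x+y,\nabla u(x+y))\ge\Phi(x+y,\xi)+\partial_\xi\Phi(x+y,\xi)\cdot(\nabla u(x+y)-\xi).$$
On the right, we replace $x+y$ by $x$ in the first argument of $\Phi$ and of $\partial_\xi\Phi$, and then average in $y$. The linear term disappears, and
$$
\Phi(x,\nabla g)\le\Phi(\cdot,\nabla u)*\phi_\varrho+C\varrho^\alpha(1+|\nabla g|)^{q-1}(1+|\nabla u|*\phi_\varrho).
$$
The integral of the last term is at most $C\varrho^{\alpha+m-q}$, because
$$(1+|\nabla g|)^{q-1}\le C\varrho^{m-q}(1+|\nabla g|)^{m-1}.$$
Moving the mollifier onto $\eta$ costs $C\varrho$. We choose $\eps=\varrho^{m/q}$ in \eqref{comploc}. Since $m/q\ge m-q+1$, we obtain
$$\mathcal D\le C\varrho^{m-q+\alpha}=C\varrho^{m-p+\gamma}.$$
In $B_r$ we have $|\nabla v|\le C_1/\varrho$. Therefore
$$\int_{B_r\cap\{|\nabla u|>2C_1/\varrho\}}|\nabla u|^p\,dx\le C\varrho^{m-p+\gamma}$$
for all small $\varrho$. This bounds $\nabla u$ in $L^{m+\gamma/2}(B_r)$. After finitely many steps, $\nabla u$ is bounded in $L^q_{\rm loc}$. Consequently, $u$ satisfies the Euler--Lagrange equation for compactly supported test functions in $W^{1,q}$.

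\emph{Step 2: Moser iteration.} Let $m\ge q$, $1\le r<r'<2$ and $\delta=(r'-r)/100$. Suppose that $K=\max\{1,\|\nabla u\|_{L^m(B_{r'})}\}$ is finite. For $|h|\le\delta$, put
$$w=\tau_hu,\qquad V=|\nabla u|+|\nabla u(\cdot+h)|.$$
Let $\eta$ be a cut-off between $B_{r+6\delta}$ and $B_{r+7\delta}$. We test the difference of the equations at $x+h$ and at $x$ with $\eta|w|^{m-q}w$. This gives
\begin{align*}
\int\eta|w|^{m-q}V^{p-2}|\nabla w|^2
&\le C\int_{B_{r+7\delta}}\Bigl(|h|^\alpha(1+V)^q|w|^{m-q}+\delta^{-1}(1+V)^{q-1}|w|^{m-q+1}\Bigr)\\
&\le C\delta^{-1}K^m|h|^{m-p+\gamma}.
\end{align*}
Since $|w|\le2M$, we may replace $|w|^{m-q}$ by $|w|^{m-p}$ on the left, changing the constant by a factor independent of $m$. Moreover,
$$\int\eta|w|^{m-p}V^p\le CK^m|h|^{m-p}.$$
Let $G(\xi)=|\xi|^{m/p-1}\xi$. By \eqref{cs}, for $|z|\le|h|$,
$$
\|\tau_zG(w)\|^p_{L^p(B_{r+4\delta})}\le|h|^pm^p\int\eta|w|^{m-p}|\nabla w|^p\le C(m/\delta)^NK^m|h|^{m+\gamma/2}.
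$$
This is \eqref{scale} with $\ell=p$. The rest of the proof of Proposition \ref{moser} applies unchanged. Iterating from $m=q$, as in the proof of Theorem \ref{thm2}, we obtain the claim.
\end{proof}

\section{Sharpness of the gap condition}\label{sec8}

The example is a nonlocal version of the saddle constructions in \cite{Zhi95,ELM04}. Two chains on which the $q$-phase is active carry opposite values to the origin.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $r_j=2^{-j}$ and $P_j^\pm=B_{r_j/20}(\pm r_je_1)$ for $j\ge0$. Fix $0\le\phi\in C_c^\infty(B_{1/20})$, not identically zero, and put $\phi_j^\pm(x)=\phi(x/r_j\mp e_1)$. For $K\ge1$, define
$$
a(x,y)=K\sum_{j\ge0}\sum_\pm r_j^\alpha\bigl(\phi_j^\pm(x)\phi_{j+1}^\pm(y)+\phi_{j+1}^\pm(x)\phi_j^\pm(y)\bigr)\Bigl(\frac{|x-y|}{r_j}\Bigr)^{d+tq}.
$$
The terms have disjoint supports and uniformly bounded $C^{0,\alpha}$ norms. Hence $a\in C^{0,\alpha}(\R^{2d})$.

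Let $u$ minimize the double phase energy among the functions that agree outside $B_{3/4}$ with a fixed $u_0\in C_c^\infty(\R^d\setminus\overline{B}_{3/4})$. We choose $u_0$ with $|u_0|\le1$ and $u_0=\pm1$ on $P_0^\pm$. Such a minimizer exists by the direct method, and $|u|\le1$ by truncation. Let $\pi_j^\pm$ be the probability measure proportional to $\phi_j^\pm\,dx$. The $q$-part of the energy equals
$$cK\sum_{j\ge0}\sum_\pm r_j^{d+\alpha-tq}E_j^\pm,\qquad E_j^\pm=\iint|u(x)-u(y)|^q\,d\pi_j^\pm(x)\,d\pi_{j+1}^\pm(y).$$
Below, constants are independent of $K$ and $j$.

Fix $j$ and a sign, say $+$. There is $k\in[-1,1]$ with $\int|u-k|^q\,d\pi_j^+\le E_j^+$; for $j=0$ we take $k=1$. Let $\zeta_i$ be a cut-off between $P_i^+$ and $B_{r_i/10}(r_ie_1)$. Put
$$\zeta=\sum_{i>j}\zeta_i,\qquad\eta=\zeta^p,\qquad v=u+\eta(k-u).$$
Replacing $u$ by $v$ annihilates $E_i^+$ for $i>j$. It does not increase $E_j^+$, and it leaves the other terms unchanged. For $j=0$ it also annihilates $E_0^+$.

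By convexity, $|\tau_zv|^p\le|\tau_zu|^p+C|\tau_z\zeta|^p$. Since $sp<d$, the $p$-part of the energy increases by at most
$$C[\zeta]^p_{W^{s,p}(\R^d)}\le C\Bigl(\sum_{i>j}r_i^{(d-sp)/p}\Bigr)^p\le Cr_j^{d-sp}.$$
By minimality,
$$E_j^\pm\le CK^{-1}r_j^{tq-sp-\alpha}\qquad\text{for all }j\ge0.$$
Since $tq>sp+\alpha$, we have $\sum_j(E_j^\pm)^{1/q}\le\frac12$ for large $K$. The averages $\int u\,d\pi_j^\pm$ equal $\pm1$ for $j=0$, and consecutive ones differ by at most $(E_j^\pm)^{1/q}$. Therefore
$$\int u\,d\pi_j^+\ge\frac12,\qquad\int u\,d\pi_j^-\le-\frac12\qquad\text{for every }j.$$
Thus no representative of $u$ is continuous at the origin.
\end{proof}

\end{document}
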